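\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\vp{\varphi}
\def\la{\lambda}
\def\ML{\mathcal{L}}
\def\MD{\mathcal{D}}
\def\ME{\mathcal{E}}
\def\MM{\mathcal{M}}
\def\MK{\mathcal{K}}
\def\X{\mathfrak{X}}
\def\ls{\lesssim}
\def\gt{\tilde\gamma}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}

\title{Spiral waves around a convex obstacle for excitable reaction-diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a reaction-diffusion system with a nondegenerate travelling pulse, set outside a large strictly convex obstacle of the plane. We prove that it has a time-periodic solution in which the pulse circulates around the obstacle and sends a wave train to infinity. Wiener and Rosenblueth predicted these waves in 1946 from a kinematic model. We justify their description by involutes and compute the period up to a bounded error. No symmetry is assumed and some species may not diffuse. In particular, the result holds for the classical FitzHugh--Nagumo system. The proof builds on the Lyapunov--Schmidt splitting used by Pauthier \cite{Pauthier} for bistable fronts in cylinder-like domains.
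\end{abstract}

\tableofcontents

\section{Introduction}
This paper is devoted to entire solutions that turn forever around an obstacle in an excitable medium. We study the system
\begin{equation}\label{RD}
\begin{cases}
\partial_t u=D\Delta u+F(u), & t\in\R,\ x\in\Omega,\\
D\,\partial_\nu u=0, & t\in\R,\ x\in\partial\Omega,
\end{cases}
\end{equation}
in an exterior domain $\Omega\subset\R^2$. Here $F:\R^m\to\R^m$ is smooth, $F(0)=0$, and $D$ is diagonal with entries $D_i\ge0$. We denote by $I$ the set of indices with $D_i>0$, and by $J$ its complement, which may be empty. The rest state is stable:
\begin{itemize}
\item[(H1)] The eigenvalues of the matrices $F'(0)-k^2D$, $k\in\R$, and those of the block $F'_{JJ}(0)$, have negative real parts.
\end{itemize}
The medium carries a pulse, that is, a speed $c>0$ and a profile $\vp\not\equiv0$ with
\begin{equation}\label{TW}
D\vp''+c\vp'+F(\vp)=0
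\end{equation}
and $\vp(\pm\infty)=0$. We set $\ML=D\partial_\xi^2+c\partial_\xi+F'(\vp)$ and assume that translation is the only neutral mode of the planar pulse:
\begin{itemize}
\item[(H2)] The bounded solutions of $\ML w=0$ are the multiples of $\vp'$, and $\ML w=\vp'$ has no bounded solution. For $(k,\omega)\in\R^2\setminus\{0\}$, the only bounded solution of $\ML w-k^2Dw=i\omega w$ is $0$.
\end{itemize}
By (H1), $\vp$ decays exponentially and $\ML$ is Fredholm of index zero (see \cite{Sandstede}). Hence there is an exponentially decaying $\psi$ with $\ML^*\psi=0$ and $\int\psi\cdot\vp'=1$. The last assumption says that curvature slows down an expanding wave:
\begin{itemize}
\item[(H3)] $d:=\int_\R\psi\cdot D\vp'>0$.
\end{itemize}

\paragraph{Motivations}
To explain atrial flutter, Wiener and Rosenblueth \cite{WR} considered an excitation front that moves with constant normal speed $c$ around a convex obstacle. They found a periodic regime, in which the front is an involute of the boundary and the period is the perimeter divided by $c$. Such waves are now called re-entrant, pinned or anchored spirals. Their existence has been proved in models where the wave is replaced by a moving curve. For an excitable system of the form (\ref{RD}) we know of no proof in the literature, even when the obstacle is a disc.

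There are three difficulties. The system has no comparison principle. The curvature of an involute is infinite where it meets the obstacle. Finally, unless the obstacle is a disc, the wave is stationary in no frame, so that methods based on the radial variable do not apply.

\paragraph{The domain}
Let $K\subset\R^2$ be a compact convex set with $0$ in its interior, whose boundary is $C^\infty$ and has curvature $\kappa>0$. Let $\Gamma$ be a counterclockwise arclength parametrisation of $\partial K$. For large $R$ we set
$$\Omega=\R^2\setminus RK,\qquad \Gamma_R(s)=R\,\Gamma(s/R),\qquad \kappa_R(s)=R^{-1}\kappa(s/R).$$
For $x\in\overline\Omega$ we write $r=|x|$, we denote by $n$ the distance from $x$ to $\partial\Omega$, and by $\Gamma_R(\sigma)$ the nearest boundary point. Thus $r$ is comparable with $R+n$. The point $x$ also lies on exactly one forward tangent ray:
$$x=\Gamma_R(s)+\tau\,\mathbf e,\qquad \mathbf e=\Gamma_R'(s),\qquad\tau\ge0.$$
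The involutes are the level curves of $s+\tau$.

A \emph{phase with increment $L$} is a function on the universal cover of $\overline\Omega$ that increases by $L$ at each counterclockwise turn. For instance, $s$ and $\sigma$ are phases with increment $|\partial\Omega|$. Let $-a_0=-1.0187\ldots$ be the largest zero of $\Ai'$, where $\Ai$ is the Airy function. For $\beta>0$ we introduce the phase $B_\beta$ and its increment $L_\beta$:
$$B_\beta=s+\tau+\frac{a_0}{(2\beta^2)^{1/3}}\int_0^s\kappa_R^{2/3},\qquad
L_\beta=|\partial\Omega|+\frac{a_0}{(2\beta^2)^{1/3}}\int_{\partial\Omega}\kappa_R^{2/3}.$$

\paragraph{Results and organisation of the paper}
For large $L$, equation (\ref{TW}) has an $L$-periodic solution $\vp_L$, with a speed $c_L$, that is exponentially close to the pulse on each period (Lemma \ref{trains} below). Set $\beta_*=c/(2d)$. Our main result is the following.

\begin{theorem}\label{main}
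Assume (H1)--(H3). There are $R_0$ and $C$ such that, for every $R\ge R_0$, there exist a phase $\chi$ with some increment $L$ and a classical solution $u$ of (\ref{RD}), periodic in time with period $T=L/c_L$, such that
\begin{equation}\label{profile}
|u(t,x)-\vp_L(\chi(x)-c_Lt)|\le C r^{-3/5}\qquad\text{in }\R\times\Omega.
\end{equation}
The phase satisfies $|\nabla\chi-\mathbf e|\le Cr^{-1/3}$, and $|\chi-B_{\beta_*}|\le C\log r$ for $0\le s\le|\partial\Omega|$. The period satisfies
\begin{equation}\label{period}
\Big|\,cT-|\partial\Omega|-a_0\Big(\frac{2d^2}{c^2}\Big)^{1/3}\int_{\partial\Omega}\kappa_R^{2/3}\,\Big|\le C.
\end{equation}
If $K$ is the unit disc, $u$ can be chosen rigidly rotating, with angular velocity
\begin{equation}\label{frequency}
cR^{-1}-a_0(2d^2c)^{1/3}R^{-5/3}+O(R^{-2}).
\end{equation}
\end{theorem}

Since $\mathbf e-x/r\to0$ as $r\to\infty$, the solution converges at infinity to outgoing planar wave trains. The integral in (\ref{period}) is of order $R^{1/3}$, so the correction to the Wiener--Rosenblueth period is unbounded.

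We start from the idea of Pauthier \cite{Pauthier}, who constructs an entire solution of a bistable equation in a domain that converges to a cylinder. He writes the solution as a wave with an unknown, spatially dependent shift, plus a remainder. He then projects the equation on the range $\mathcal R(\ML)$ and on the kernel $\mathcal N(\ML)$, and uses the decay of the geometric errors to close the estimates between the two equations. This part of his argument does not rest on comparison. In our setting the shift is unbounded, and the equation on the kernel is no longer a heat equation with small data. It is the nonlinear problem
\begin{equation}\label{HJ}
\ME_\beta(\chi):=\Delta\chi-\beta\big(|\nabla\chi|^2-1\big)=\rho\ \text{ in }\Omega,\qquad\partial_\nu\chi=0\ \text{ on }\partial\Omega,
\end{equation}
in which the increment of $\chi$ is unknown. We study it first, for a given source $\rho$.

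\begin{theorem}\label{phase}
Fix $a\in(0,1/3)$ and let $R$ be large. Let $\beta\in[\beta_*/2,2\beta_*]$, and let $\rho\in W^{3,\infty}(\Omega)$ satisfy $|\nabla^j\rho|\le r^{-1-a}$ for $0\le j\le3$. Then (\ref{HJ}) is solved by a $C^4$ phase $\chi$, with increment $L$, such that
$$|L-L_\beta|\le C,\quad|\nabla\chi-\mathbf e|\le Cr^{-1/3},\quad|\nabla^2\chi|\le Cr^{-3/5},\quad|\nabla^3\chi|+|\nabla^4\chi|\le C,$$
and $|\chi-B_\beta|\le C\log r$ for $0\le s\le|\partial\Omega|$. The constant $C$ does not depend on $R,\beta,\rho$. The map $(\beta,\rho)\mapsto(L,\nabla\chi)$ is continuous from $\R\times C_{loc}(\overline\Omega)$ to $\R\times C^2_{loc}(\overline\Omega)$. If $K$ is the unit disc and $\rho$ is radial, then $\chi-\frac L{2\pi}\arg x$ is radial.
\end{theorem}

We finally check the hypotheses for the FitzHugh--Nagumo system
\begin{equation}\label{FHN}
\partial_tu_1=\Delta u_1+f(u_1)-u_2,\qquad\partial_tu_2=\e(u_1-bu_2),\qquad f(v)=v(1-v)(v-\theta).
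\end{equation}

\begin{theorem}\label{thmFHN}
Fix $\theta\in(0,1/2)$ and a small $b>0$. For all sufficiently small $\e>0$, system (\ref{FHN}) and its fast pulse satisfy (H1)--(H3), with $d=1+O(\e)$. Hence Theorem \ref{main} applies to (\ref{FHN}).
\end{theorem}

The introduction ends with some facts on wave trains. Theorem \ref{phase} is proved in Section \ref{s2}, from an explicit approximate solution and a principal eigenvalue problem. Theorem \ref{main} is proved in Section \ref{s3}. There is no spectral gap there, because long modulations of the wave are almost neutral. We therefore apply the splitting only to low spatial frequencies, with a threshold that tends to $0$ at infinity. The source $\rho$ is then smooth and slowly varying, and a fixed point argument closes without loss of derivatives. Theorem \ref{thmFHN} is proved in Section \ref{s4}.

\paragraph{Bibliographical remarks}
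Spiral waves have been constructed in oscillatory media, for $\lambda$--$\omega$ systems \cite{KH} and near a Hopf bifurcation \cite{Scheel}. The general theory of Sandstede and Scheel \cite{SS} takes the existence of a spiral as an assumption. For excitable media there is a large formal theory, see \cite{TK,Bernoff}.

The closest rigorous work is that of Li and Scheel \cite{LS}, who point out the lack of existence results for excitable systems. They consider a curve that moves by forced curvature flow and is attached to a circle. They construct a rotating solution, prove its stability, and obtain for this model the expansion (\ref{frequency}), with remainder $O(R^{-7/3})$. A fourth-order law of motion is treated in \cite{Cortez}. Theorem \ref{main} gives existence for the reaction-diffusion system itself, shows that their coefficient is the correct one, and removes the rotational symmetry. For the passage of a scalar bistable front around an obstacle see \cite{BHM}, and for almost planar curved waves in systems see \cite{HS}.

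The viscous eikonal equation (\ref{HJ}) and its linearisation by the Cole--Hopf transform are classical in phase dynamics \cite{Kuramoto}. Our approximate phase is the Kravtsov--Ludwig ansatz for caustics and creeping waves \cite{Ludwig,LBL}, taken at an imaginary wavenumber. Planar FitzHugh--Nagumo pulses in cylinders were studied in \cite{TNMKI}. Section \ref{s4} only derives the transverse property that we need from the known one-dimensional theory.

\paragraph{Some preliminary material}
We write $A\ls B$ for $A\le CB$, where $C$ does not depend on $R,L,\beta,\rho$ or on the point. The parameters $R$ and $L$ are always large. We fix a smooth function $\vartheta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subparagraph{Wave trains and spectral decomposition}
Let $\X_L$ be the space of continuous $L$-periodic vector functions, with the supremum norm and the pairing $\langle v,w\rangle=\int_0^Lv\cdot w$. Let $\MD_L$ be the space of $w\in\X_L$ with $w_I\in C^2$ and $w_J\in C^1$, with its natural norm. The following lemma is classical (see \cite{SS01} and its references). We include a proof for the sake of the uniform bounds.

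\begin{lem}\label{trains}
For large $L$ there is a solution $(c_L,\vp_L)$ of (\ref{TW}) with $\vp_L\in\MD_L$. The linearised operator $\ML_L:\MD_L\to\X_L$ has kernel $\R\vp_L'$. There are a smooth periodic $\psi_L$ and an operator $G_L:\X_L\to\MD_L$ with
$$\ML_L^*\psi_L=0,\qquad\langle\psi_L,\vp_L'\rangle=1,\qquad\ML_LG_Lg=g-\langle\psi_L,g\rangle\vp_L',$$
and $\|G_L\|+\|\vp_L\|_{C^3}+\|\psi_L\|_{W^{2,1}(0,L)}\ls1$. Set $d_L=\langle\psi_L,D\vp_L'\rangle$ and $\beta_L=-\langle\psi_L,D\vp_L''\rangle/d_L$. Then
$$|c_L-c|+|d_L-d|+|\beta_L-\beta_*|+\sup_{|\xi|\le L/2}|\vp_L-\vp|$$
is exponentially small in $L$. After rescaling the period to $1$, all these objects are continuous in $L$.
\end{lem}

\begin{proof}
Let $\vp^\sharp=\sum_{j\in\mathbb Z}\vp(\cdot+jL)$, and define $\psi^\sharp$ in the same way. The operator
$$(w,\alpha)\mapsto\big(Dw''+cw'+F'(\vp^\sharp)w+\alpha(\vp^\sharp)',\ \langle\psi^\sharp,w\rangle\big)$$
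from $\MD_L\times\R$ to $\X_L\times\R$ has index zero. Its inverse exists and is bounded uniformly for large $L$. Otherwise there are $L\to\infty$ and unit vectors $(w,\alpha)$ whose images tend to $0$. Pairing with $\psi^\sharp$ gives $\alpha\to0$, so $\|w\|_\infty$ stays away from $0$. Take a maximum point of $|w|$ in $[-L/2,L/2]$ and pass to the limit around it. If these points stay bounded, we get a bounded $w\ne0$ with $\ML w=0$ and $\int\psi\cdot w=0$, which contradicts (H2). If not, we get a nonzero bounded solution of the equation linearised at $0$, which contradicts (H1).

The function $\vp^\sharp$ solves (\ref{TW}) up to an exponentially small error. The contraction principle gives an exact solution $(c_L,\vp_L)$ exponentially close to $(c,\vp^\sharp)$. Replace $(c,\vp^\sharp)$ by $(c_L,\vp_L)$ in the operator above, and write the preimage of $(g,0)$ as $(G_Lg,\langle\psi_L,g\rangle)$. The measure $\psi_L$ annihilates the range of $\ML_L$, so it is a smooth solution of the adjoint equation. Pairing the equation for $G_Lg$ with $\psi^\sharp$ shows that $\psi_L-\psi^\sharp$ is exponentially small in $L^1(0,L)$. The bounds on derivatives follow from the differential equations. Finally $\ML(\xi\vp')=2D\vp''+c\vp'$, so that $\int\psi\cdot D\vp''=-c/2$.
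\end{proof}

\subparagraph{Non-diffusing components}
The matrix $F'_{JJ}(0)$ is stable and $\int_0^L|\vp_L|\ls1$. By Gronwall's lemma, the solutions of $c_Lw'+F'_{JJ}(\vp_L)w=0$ decay exponentially as $\xi$ decreases, uniformly in $L$. Hence, on continuous $L$-periodic functions,
\begin{equation}\label{ode}
\big\|\big(c_L\partial_\xi+F'_{JJ}(\vp_L)\big)^{-1}\big\|\ls1.
\end{equation}

\section{The phase equation: proof of Theorem \ref{phase}}\label{s2}
We compare $\chi$ with the following approximate solution, which is constructed in Section \ref{airy}.

\begin{lem}\label{approx}
There is a smooth phase $\chi_0$ with increment $L_\beta$, continuous in $\beta$, such that $\partial_\nu\chi_0=0$ and
\begin{gather*}
|\ME_\beta(\chi_0)|\ls Rr^{-2},\qquad|\chi_0-B_\beta|\ls\log r,\\
|\nabla\chi_0-\mathbf e|\ls r^{-1/3},\qquad|\nabla\chi_0-x/r|\ls R/r,\qquad|\nabla^2\chi_0|\ls r^{-2/3}.
\end{gather*}
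Each higher derivative is uniformly bounded. For the unit disc, $\nabla\chi_0$ is rotation invariant.
\end{lem}

By convexity $\tau\,\mathbf e\cdot\nabla n\ge n$, and $\tau\ls\sqrt{nr}$. Also $\nabla\sigma=\Gamma_R'(\sigma)/(1+\kappa_Rn)$, so that $\mathbf e\cdot\nabla\sigma=1+O(n/R)$ and $|x\cdot\nabla\sigma|\ls R^2/r$. Hence, for some constant $M$,
\begin{gather}
\nabla\chi_0\cdot\nabla n\ge-CR^{-1/3}\ \text{ in }\Omega,\qquad\nabla\chi_0\cdot\nabla n\gtrsim\sqrt{n/r}\ \text{ for }n\ge MR^{1/3},\label{dn}\\
\nabla\chi_0\cdot\nabla\sigma=1+O(R^{-1/3}+n/R),\qquad|\nabla\chi_0\cdot\nabla\sigma|\ls R^2r^{-2}.\label{ds}
\end{gather}
To adjust the increment we use the phase
$$S=\sigma+C_1R\int_0^{n/R}\frac{t\,dt}{(1+t)^{2+a}}.$$
For a small $c_1>0$, we have $\nabla\chi_0\cdot\nabla\sigma\ge1/2$ when $n\le c_1R$, and $\nabla\chi_0\cdot\nabla n\gtrsim1$ when $n\ge c_1R$. If the constant $C_1$ is large, (\ref{dn}) and (\ref{ds}) therefore give
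\begin{equation}\label{S}
\nabla\chi_0\cdot\nabla S\gtrsim(R/r)^{1+a},\qquad|\nabla S|\ls R/r,\qquad|\nabla^2S|\ls Rr^{-2},\qquad\partial_\nu S=0.
\end{equation}
For $\mu\in\R$ set $\chi_\mu=\chi_0+\mu S/R$, a phase with increment $L_\beta+\mu|\partial K|$. If $z>0$ is single-valued, then $\chi=\chi_\mu-\beta^{-1}\log z$ solves (\ref{HJ}) if and only if
\begin{equation}\label{eqz}
\Delta z-Q\cdot\nabla z=Vz,\quad\partial_\nu z=0,\qquad\text{where }Q=2\beta\nabla\chi_\mu,\quad V=\beta\big(\ME_\beta(\chi_\mu)-\rho\big).
\end{equation}

\begin{prop}\label{propz}
Under the assumptions of Theorem \ref{phase}, problem (\ref{eqz}) has a solution $(\mu,z)$ with $|\mu|\le C$ and $C^{-1}\le z\le1$. Moreover $|V|\ls R^ar^{-1-a}$.
\end{prop}

\subsection{A preliminary result: estimates along the drift}
An elliptic equation with a slowly varying drift becomes a heat equation in a frame that follows the drift. This gives the following bounds.

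\begin{lem}\label{local}
Fix $b\in[1/2,2/3]$ and $p\in[b,2]$. Let $Q$ be a vector field on $\overline\Omega$, tangent to $\partial\Omega$, with $|Q|\ls1$ and $|\nabla Q|\ls r^{-b}$. Suppose that
$$|\Delta w-Q\cdot\nabla w|\ls r^{-p},\qquad\partial_\nu w=0,\qquad|w|\ls r^{b-p},\qquad|\nabla^3w|\ls1.$$
Then $|\nabla w|\ls r^{b/2-p}$, and $|\nabla^2w|\ls r^{-p'}$ for every fixed $p'<p$.
\end{lem}

\begin{proof}
Fix $x_0\in\Omega$, and let $r_0=|x_0|$, $\la=r_0^{b/2}$ and $h=\Delta w-Q\cdot\nabla w$.

Suppose first that $n(x_0)\ge\la$. Let $\dot x(t)=Q(x(t))$ with $x(0)=x_0$. Integration along normals gives $|Q\cdot\nabla n|\ls nr^{-b}$. Hence $n(x(t))\ge\la/2$ for $|t|\le c_0\la^2$, where $c_0>0$ is a constant. For these $t$ and for $|y|\le\la/4$, the function $\tilde w(t,y)=w(x(t)+y)$ solves
$$\partial_t\tilde w=\Delta\tilde w-\big(Q(x(t)+y)-Q(x(t))\big)\cdot\nabla\tilde w-h.$$
The new drift is $O(1/\la)$.

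Suppose now that $n(x_0)<\la$. Let $\Gamma_R(\sigma(t))$ be the trajectory of $Q$ on $\partial\Omega$ with $\sigma(0)=\sigma(x_0)$. In the coordinates $(\sigma,n)$, set
\begin{equation}\label{frame}
\tilde w(t,y_1,y_2)=w(\sigma(t)+y_1,y_2).
\end{equation}
On any half-cylinder $|t|\ls\la^2$, $|y|\ls\la$, $y_2\ge0$, this function solves a parabolic equation with Neumann condition. The leading part is $(1+\kappa_Ry_2)^{-2}\partial_1^2+\partial_2^2$, and the drift is again $O(1/\la)$.

In both cases we rescale by $\la$ and apply the local $W^{2,1}_q$ estimates \cite[Chap.~IV]{LSU} with $q>4$. On a smaller cylinder they give $|\nabla\tilde w|\ls\la r_0^{-p}$ and $\|\nabla^2\tilde w\|_{L^q}\ls\la^{4/q}r_0^{-p}$. Restricting to $|t|\le1$, we get the same $L^q$ bound for $\nabla^2w$ on $B_1(x_0)\cap\Omega$. Since $\nabla^3w$ is bounded, it follows that $|\nabla^2w(x_0)|^{1+2/q}\ls\la^{4/q}r_0^{-p}$. We conclude by taking $q$ large.
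\end{proof}

\subsection{Proof of Theorem \ref{phase} with Proposition \ref{propz}}
Schauder estimates on unit balls bound $z$ in $C^{4,1/2}$. Lemma \ref{local} with $b=p=2/3$ gives $|\nabla z|\ls r^{-1/3}$ and $|\nabla^2z|\ls r^{-3/5}$. With Lemma \ref{approx} and (\ref{S}), this proves all the bounds for $\chi=\chi_\mu-\beta^{-1}\log z$.

We now show that $\nabla\chi$ does not depend on the choice of $(\mu,z)$ in Proposition \ref{propz}. Let $(\mu',z')$ be another choice, with $\mu'\le\mu$, and let $\chi'$ be its phase. The operator $A=\Delta-\beta(\nabla\chi+\nabla\chi')\cdot\nabla$ annihilates $\chi-\chi'$. Its drift is $2\beta\nabla\chi_0+O(r^{-1/3})$. Since $a<1/3$, (\ref{S}) gives $AS<0$, and (\ref{dn}) gives $An<0$ for $n\ge R$. The function
$$w=\chi-\chi'-(\mu-\mu')S/R$$
is single-valued and bounded, with $Aw\ge0$ and $\partial_\nu w=0$. Apply the maximum principle to $w-\e n$ in $\{n\ge R\}$ and let $\e\to0$. We find that $w$ attains its supremum in $\{n\le R\}$. By the strong maximum principle and Hopf's lemma, $w$ is constant. Then $\mu=\mu'$, because $AS<0$.

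The continuity statement follows from this uniqueness and from local compactness. For the disc and a radial $\rho$, each rotation of $z$ is a constant multiple of $z$, so $z$ is radial. \qed

\subsection{Proof of Lemma \ref{approx}}\label{airy}
We first work outside $K$, in the variable $X=x/R$. Until $\chi_0$ is defined, the letters $s,\tau,\sigma,n$ refer to this scale.

\paragraph{The two families of involutes}
Each $X$ can be written as $\Gamma(s_\pm)+\tau_\pm\Gamma'(s_\pm)$, with $\pm\tau_\pm\ge0$ and $s_+\le\sigma\le s_-$. Let $j(s)=2^{-1/3}\int_0^s\kappa^{2/3}$. We define $\zeta,\eta,\zeta_1,\eta_1$ by
\begin{equation}\label{evenodd}
s_\pm+\tau_\pm=\zeta\pm\tfrac23\eta^{3/2},\qquad j(s_\pm)=\zeta_1\mp\eta^{1/2}\eta_1.
\end{equation}
We have $\eta>0$ outside $K$, because a convex arc is shorter than the two tangent segments that enclose it.

These four functions are smooth up to $\partial K$. Indeed, for $X=\Gamma(s)+\tau\Gamma'(s)$ with $\tau$ small and of either sign, Taylor's formula gives
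$$n=\tfrac12\kappa\tau^2+O(\tau^3),\qquad s+\tau=\sigma+\tfrac13\kappa^2\tau^3+O(\tau^4).$$
So $(s,\tau)$ is a smooth function of $(\sigma,v)$, where $v=\operatorname{sign}(\tau)\sqrt n$, and
$$s=\sigma-\sqrt{2/\kappa}\,v+O(v^2),\qquad s+\tau=\sigma+\tfrac23\sqrt{2\kappa}\,v^3+O(v^4).$$
The formulas (\ref{evenodd}) are decompositions into even and odd parts in $v$, and a smooth even function of $v$ is a smooth function of $v^2$ \cite{Whitney}. This proves smoothness. It also gives $\eta=(2\kappa)^{1/3}n+O(n^2)$, and $\eta_1=1$ on $\partial K$.

Say that a function has \emph{order $p$} if its derivatives of each order $i$ are $O(|X|^{p-i})$ at infinity, in every sector. Apply the implicit function theorem to $|X|^{-1}\det(X-\Gamma(s),\Gamma'(s))=0$. It shows that $s_\pm$ are smooth functions of $(X/|X|,1/|X|)$ up to $1/|X|=0$. Hence $\zeta$ and $\zeta_1$ have order $0$, while $\eta_1$ and $\eta-(3|X|/2)^{2/3}$ have order $-1/3$.

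We have $\nabla(s_\pm+\tau_\pm)=\Gamma'(s_\pm)$. This is a unit vector, orthogonal to $\nabla j(s_\pm)$. Adding and subtracting these relations for the two signs, we get
\begin{equation}\label{eik}
\begin{aligned}
|\nabla\zeta|^2+\eta|\nabla\eta|^2&=1,&\nabla\zeta\cdot\nabla\eta&=0,\\
\nabla\zeta\cdot\nabla\zeta_1-\eta\nabla\eta\cdot\nabla\eta_1-\tfrac12\eta_1|\nabla\eta|^2&=0,\qquad&\nabla\zeta_1\cdot\nabla\eta&=\nabla\zeta\cdot\nabla\eta_1.
\end{aligned}
\end{equation}
Since $\eta$ and $\eta_1$ are constant on $\partial K$, it follows that $\partial_\nu\zeta=\partial_\nu\zeta_1=0$ there. Set
$$\e=a_0(\beta R)^{-2/3},\qquad\zeta_\e=\zeta+\e\zeta_1,\qquad\eta_\e=\eta-\e\eta_1.$$
By (\ref{eik}), the terms of order $\e$ cancel in the following expressions:
\begin{equation}\label{eike}
|\nabla\zeta_\e|^2+\eta_\e|\nabla\eta_\e|^2-1=O(\e^2|X|^{-2}),\qquad\nabla\zeta_\e\cdot\nabla\eta_\e=O(\e^2|X|^{-7/3}).
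\end{equation}

\paragraph{The Airy ansatz}
Let $y=(\beta R)^{2/3}\eta_\e$. Then $y\ge-a_0$, with equality on $\partial K$. On $[-a_0,\infty)$ the function $q=-\Ai'/\Ai$ is smooth and satisfies
$$q(-a_0)=0,\qquad q'=q^2-y,\qquad q(y)=\sqrt y+O(1/y)\ \text{ as }y\to\infty,$$
and its derivatives are bounded. Choose $r_K$ with $K\subset B_{r_K}$, and define
$$\hat\chi(x)=R\zeta_\e(X)-\beta^{-1}\log\Ai(y),\qquad\chi_0=\hat\chi+\frac{1-\vartheta(|X|/r_K)}{3\beta}\log|X|.$$
The increment is $R\big(|\partial K|+\e j(|\partial K|)\big)=L_\beta$. Let $\tilde q=(\beta R)^{-1/3}q(y)$. With derivatives in $x$ on the left and in $X$ on the right, we have
\begin{align*}
\nabla\hat\chi&=\nabla\zeta_\e+\tilde q\,\nabla\eta_\e,\\
\nabla^2\hat\chi&=R^{-1}\big(\nabla^2\zeta_\e+\tilde q\,\nabla^2\eta_\e\big)+\beta(\beta R)^{-2/3}q'(y)\,\nabla\eta_\e\otimes\nabla\eta_\e.
\end{align*}
Since $y-(\beta R)^{2/3}\eta=-a_0\eta_1$ is bounded, $|\tilde q-\sqrt\eta|\ls R^{-1/3}$. Moreover $\mathbf e=\nabla\zeta+\sqrt\eta\,\nabla\eta$ and $|\nabla\eta_\e|\ls|X|^{-1/3}$. The boundary condition and the bounds on derivatives follow. The expansion $-\log\Ai(y)=\frac23y_+^{3/2}+O(\log(2+y_+))$ gives
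$$\chi_0=R\big(\zeta+\tfrac23\eta^{3/2}\big)+R\e\big(\zeta_1-\eta^{1/2}\eta_1\big)+O(\log r)=B_\beta+O(\log r).$$
Finally, the identity $q'=q^2-y$ yields
$$\ME_\beta(\hat\chi)=R^{-1}(\Delta\zeta_\e+\tilde q\,\Delta\eta_\e)-\beta\big(|\nabla\zeta_\e|^2+\eta_\e|\nabla\eta_\e|^2-1+2\tilde q\,\nabla\zeta_\e\cdot\nabla\eta_\e\big).$$
The second term is $O(Rr^{-2})$ by (\ref{eike}). The first is $O(1/R)$ for bounded $|X|$, and equals $\frac2{3r}+O(Rr^{-2})$ for large $|X|$. In these two regions, the logarithmic term of $\chi_0$ adds $O(1/R)$ and $-\frac2{3r}+O(Rr^{-2})$ respectively. Hence $|\ME_\beta(\chi_0)|\ls Rr^{-2}$. \qed

\subsection{Proof of Proposition \ref{propz}}
It is enough to solve (\ref{eqz}) in $\{0<n<n_1\}$, with a Neumann condition on both boundary curves and with bounds independent of $n_1\ge R$. We then let $n_1\to\infty$. Write $A=\Delta-Q\cdot\nabla$ and $\la=R^{1/3}$, and let $\Sigma=\{n\le M\la\}$ be the boundary layer.

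\paragraph{Choice of $\mu$}
For bounded $\mu$,
$$\ME_\beta(\chi_\mu)=\ME_\beta(\chi_0)-2\beta\mu R^{-1}\nabla\chi_0\cdot\nabla S+O(r^{-2}),$$
and $|\ME_\beta(\chi_0)|+|\rho|\ls R^ar^{-1-a}$. By (\ref{S}) there is a constant $C_2$ such that $V<0$ for $\mu=C_2$ and $V>0$ for $\mu=-C_2$. The principal Neumann eigenvalue of $-A+V$ is continuous in $\mu$, so it vanishes for some $|\mu|\le C_2$. Let $z>0$ be the eigenfunction, with $\max z=1$. By (\ref{ds}) and the definition of $S$, we have $|V|\ls R^ar^{-1-a}$. Since $\nabla\chi_\mu=\nabla\chi_0+O(1/r)$, the estimates (\ref{dn}) and the first estimate of (\ref{ds}) hold for $\chi_\mu$. It remains to bound $z$ from below.

\paragraph{Outside the boundary layer}
Consider the bounded, increasing and concave function
$$\Lambda(n)=C_3\int_0^{n/R}t^{-1/2}(1+t)^{-1/2-a}\,dt.$$
Outside $\Sigma$, (\ref{dn}) gives $\Lambda'Q\cdot\nabla n\gtrsim C_3R^ar^{-1-a}$, and $\Lambda'+\Delta n=o(Q\cdot\nabla n)$ as $R\to\infty$. For a large constant $C_3$ we therefore have
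$$Ae^{\Lambda}<-|V|e^{\Lambda},\qquad Ae^{-\Lambda}>|V|e^{-\Lambda}.$$
The normal derivatives on $\{n=n_1\}$ have the right signs, so $e^\Lambda$ is a positive strict supersolution and $e^{-\Lambda}$ is a subsolution. By comparison,
\begin{equation}\label{layer}
\max_\Sigma z\gtrsim1,\qquad\min z\gtrsim\min_\Sigma z.
\end{equation}

\paragraph{A box on which $z$ is large}
Choose $x_*\in\Sigma$ with $z(x_*)\gtrsim1$. Let $M'\ge M$ be a constant to be fixed, and set
$$\sigma_1=\sigma(x_*)+2M'\la^2,\qquad\mathcal B=\{n\le M'\la,\ |\sigma-\sigma_1|\le M'\la^2\}.$$
Write $z$ in the frame (\ref{frame}) that starts from $\sigma(x_*)$. This frame moves with speed $2\beta+o(1)$. After rescaling by $\la$ and even reflection, we get a positive solution of a uniformly parabolic equation, with bounded coefficients on cylinders of any fixed size. The box $\mathcal B$ is covered at rescaled times comparable with $M'$. Harnack's inequality \cite{KS} gives $z\ge c(M')>0$ on $\mathcal B$.

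\paragraph{Around the obstacle}
Fix $x\in\Sigma$, and choose its lift so that $\sigma(x)=\sigma_1+2\beta t_1$ with $0\le2\beta t_1\le|\partial\Omega|$. Let $(x_t)$ be the diffusion with generator $A$ and normal reflection, started from $x$. By (\ref{dn}), the function $w=\cosh(n/\la)$ satisfies
$$Aw=\la^{-2}w+\la^{-1}\sinh(n/\la)(\Delta n-Q\cdot\nabla n)\le\la^{-2}(C-w).$$
Reflection does not increase $w$. By It\^o's formula $\mathbb E\,w(x_t)\ls1$, hence $\mathbb E\,n(x_t)\ls\la$ for all $t$.

The function $\sigma$ has zero normal derivative on both boundary curves, and $A\sigma=-2\beta+O(R^{-1/3}+n/R)$. The martingale part of $\sigma(x_{t_1})$ has variance $O(R)$. Therefore
$$\mathbb E\,|\sigma(x_{t_1})-\sigma_1|\ls R^{1/2}+R^{2/3}\ls\la^2.$$
These two bounds do not depend on $M'$. By Markov's inequality we can fix $M'$ so that $x_{t_1}\in\mathcal B$ with probability at least $1/2$. As $t_1\|V\|_\infty\ls1$, the Feynman--Kac formula gives
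$$z(x)=\mathbb E\Big[z(x_{t_1})\exp\Big(-\int_0^{t_1}V(x_t)\,dt\Big)\Big]\gtrsim1.$$
With (\ref{layer}), this completes the proof. \qed

\section{Exterior domains: proof of Theorem \ref{main}}\label{s3}
Fix $\delta=1/200$. Let $\MK$ be the set of pairs $(\beta,\rho)\in[\beta_*/2,2\beta_*]\times W^{3,\infty}(\Omega)$ such that
$$|\rho|\le r^{-1-\delta/4},\qquad|\nabla^j\rho|\le r^{-1-\delta}\quad(j=1,2,3).$$
It is convex and compact in $\R\times C_{loc}(\overline\Omega)$. For $(\beta,\rho)\in\MK$, Theorem \ref{phase} with $a=\delta/4$ provides a phase $\chi$ and its increment $L$. We set $T=L/c_L$, $P=\nabla\chi$ and $\gamma=|P|^2-1$, so that
\begin{equation}\label{flat}
\Delta\chi=\beta\gamma+\rho,\qquad|\nabla P|+|\gamma|\ls r^{-3/5}.
\end{equation}
A continuous $T$-periodic function $u$ is called \emph{admissible} if $\partial_tu_J$ is continuous, $u_I\in W^{2,1}_{q,loc}(\R\times\overline\Omega)$ for all finite $q$, and $\partial_\nu u_I=0$.

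\begin{prop}\label{reduction}
For each $(\beta,\rho)\in\MK$ there are an admissible $u$ satisfying (\ref{profile}) and a scalar function $h(x)$ such that
\begin{equation}\label{reduced}
D\Delta u-\partial_tu+F(u)=\big[d_L\rho-h+(\beta-\beta_L)\gamma D\big]\vp_L'(\chi-c_Lt).
\end{equation}
We have $|\nabla^jh|\ls r^{-1-\delta/3-j\delta}$ for $0\le j\le3$, and $(\beta,\rho)\mapsto h$ is continuous from $\MK$ to $C_{loc}(\overline\Omega)$. For the unit disc, the same holds on the set of pairs with $\rho$ radial, with $h$ radial and $u$ a function of $(r,\chi-c_Lt)$.
\end{prop}

\subsection{Proof of Theorem \ref{main} using Proposition \ref{reduction}}
For large $R$, the continuous map $(\beta,\rho)\mapsto(\beta_L,h/d_L)$ sends $\MK$ into itself. It has a fixed point by the Schauder--Tychonoff theorem. At this point the right-hand side of (\ref{reduced}) vanishes, so $u$ solves (\ref{RD}).

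The component $u_I$ is H\"older continuous. For each $x$, the component $u_J$ is a periodic solution of $\partial_tu_J=F_J(u_I,u_J)$, and this solution is nondegenerate by (\ref{ode}) and (\ref{profile}). The implicit function theorem shows that $u_J$ is H\"older continuous too. By Schauder estimates, $u$ is a classical solution.

The bounds on $\chi$ and formula (\ref{period}) follow from Theorem \ref{phase}, because $\beta_L-\beta_*$ and $c_L-c$ are exponentially small in $R$. For the disc we take the fixed point among radial $\rho$. Then $u$ rotates rigidly with angular velocity $2\pi/T$, and (\ref{period}) gives (\ref{frequency}). \qed

\medskip
In the rest of this section we omit the index $L$ from $c_L,d_L,\vp_L,\psi_L,G_L$ and $\ML_L$. We keep it in $\beta_L$.

\subsection{A preliminary result: modulations of the wave train}
For $k=(k_1,k_2)\in\R^2$, let $\ML(k)=\ML+D(2ik_1\partial_\xi-|k|^2)$.

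\begin{lem}\label{resolvent}
For $k\ne0$, the operator $\ML(k):\MD_L\to\X_L$ is invertible, and $\|\ML(k)^{-1}\|\ls|k|^{-2}+|k|^2$.
\end{lem}

\begin{proof}
The operator has index zero. If $\ML(k)w=g$, the equation gives $\|w\|_{\MD_L}\ls(1+|k|^2)\|w\|_\infty+\|g\|_\infty$. So it suffices to prove that $\|w\|_\infty\ls(1+|k|^{-2})\|g\|_\infty$. The bounded function $\tilde w=e^{ik_1\xi}w$ satisfies
\begin{equation}\label{conj}
(\ML-k_2^2D-ick_1)\tilde w=e^{ik_1\xi}g\qquad\text{on }\R.
\end{equation}

\emph{Large $k$.} For $i\in I$, the resolvent of $D_i\partial_\xi^2+c\partial_\xi$ on bounded functions, at the point $D_ik_2^2+ick_1$, tends to $0$ as $|k|\to\infty$. Hence $\|w_I\|_\infty\le o(1)(\|w\|_\infty+\|g\|_\infty)$. By (\ref{ode}), $\|w_J\|_\infty\ls\|w_I\|_\infty+\|g\|_\infty$. The estimate follows.

\emph{Small $k$.} Write $w=\alpha\vp'+w^\perp$ with $w^\perp=G\ML w$, and let $[k]=|k_1|+|k|^2$. For small $k$, the equation gives $\|w^\perp\|_{\MD_L}\ls\|g\|_\infty+[k]\,|\alpha|$. Pairing it with $\psi$, we obtain
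$$\langle\psi,g\rangle=-\alpha d\,(2i\beta_Lk_1+|k|^2)+O\big([k]\,\|w^\perp\|_{\MD_L}\big).$$
Hence $[k]\,|\alpha|+\|w^\perp\|_{\MD_L}\ls\|g\|_\infty$.

\emph{Intermediate $k$.} If the estimate fails along a sequence $L\to\infty$, we pass to the limit in (\ref{conj}) around a maximum point of $|w|$, as in Lemma \ref{trains}. The limit contradicts (H2) or (H1).
\end{proof}

\subsection{Splitting of the problem}
Through the variable $\xi=\chi(x)-ct\in\R/L\mathbb Z$, we identify $T$-periodic functions of $(t,x)$ with $L$-periodic functions of $(x,\xi)$. The Neumann condition is the same in both sets of variables, since $\partial_\nu\chi=0$. The linearised operator $\MM=D\Delta-\partial_t+F'(\vp)$ becomes
\begin{equation}\label{M}
\MM=\ML+D\big(\Delta_x+2P\cdot\nabla_x\partial_\xi+\gamma\,\partial_\xi^2+\Delta\chi\,\partial_\xi\big).
\end{equation}
By (\ref{flat}), the function $\vp(\xi)$ leaves in (\ref{RD}) the residual
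$$D(\gamma\vp''+\Delta\chi\,\vp')=\gamma D(\vp''+\beta_L\vp')+\rho D\vp'+(\beta-\beta_L)\gamma D\vp'.$$
By the definition of $\beta_L$, the first term is orthogonal to $\psi$, so it lies in $\mathcal R(\ML)$. We remove it by means of $Y=-G[D(\vp''+\beta_L\vp')]$. As $\gamma$ does not satisfy the Neumann condition, we replace it by
$$\gt=\log(1+\gamma)+2\kappa_R(\sigma)\,n\,\vartheta(nR^{-\delta/2}).$$
On the boundary we have $\partial_n|P|^2=-2\kappa_R|P|^2$, so $\partial_\nu\gt=0$. For $u=\vp+\gt Y+v$ we get
\begin{equation}\label{split}
D\Delta u-\partial_tu+F(u)=d\rho\vp'+(\beta-\beta_L)\gamma D\vp'+g_0+\MM v+N(v),
\end{equation}
where
\begin{align*}
g_0&=(\gamma-\gt)D(\vp''+\beta_L\vp')+\rho(D-d)\vp'\\
&\qquad+D\big(\Delta\gt\,Y+2(P\cdot\nabla\gt)Y'+\gt\gamma Y''+\gt\,\Delta\chi\,Y'\big),\\
N(v)&=F(\vp+\gt Y+v)-F(\vp)-F'(\vp)(\gt Y+v).
\end{align*}

\subsection{Estimates on $g_0$}
Set $p=1-\delta/2$.

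\begin{lem}\label{rest}
We have $|\gt|\ls r^{-3/5}$, $|g_0|\ls r^{-p}$ and $|\langle\psi,g_0\rangle|\ls r^{-1-\delta/3}$.
\end{lem}

\begin{proof}
By (\ref{flat}), $|\gamma-\gt|\ls r^{-p}$, which gives the bound on $\gt$. The first two terms of $g_0$ are then $O(r^{-p})$, and they are orthogonal to $\psi$. So it suffices to show that
\begin{equation}\label{gamma}
|\Delta\gt|+|P\cdot\nabla\gt|\ls r^{-1-\delta/3}.
\end{equation}
Let $A=\Delta-2\beta P\cdot\nabla$. Differentiating (\ref{HJ}) gives $A\gamma=2|\nabla^2\chi|^2+2P\cdot\nabla\rho$. Since $|\nabla\gamma|^2\ls r^{-6/5}$, we obtain $|A\log(1+\gamma)|\ls r^{-1-\delta}$. On the support of the second term of $\gt$, we have $|P\cdot\nabla n|\ls R^{\delta/2-3/5}$. The image of this term under $A$ is therefore $O(R^{-1-\delta/2})$. Thus $|A\gt|\ls r^{-1-\delta/2}$. Lemma \ref{local}, with $b=3/5$ and exponent $1+\delta/2$, gives $|\nabla^2\gt|\ls r^{-1-\delta/3}$. Together with the bound on $A\gt$, this proves (\ref{gamma}).
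\end{proof}

\subsection{Equation on $\mathcal R(\ML)$}
We now invert $\MM$ approximately, modulo multiples of $\vp'$. Let $\X^p$ be the space of continuous functions of $(x,\xi)$ with finite norm $\|g\|=\sup r^p|g|$.

\begin{lem}\label{range}
There are linear maps $\mathcal V$ and $\mathcal H$ on $\X^p$ such that $\mathcal Vg$ is admissible, $\mathcal Hg$ is a smooth scalar function of $x$, the error
$$Eg:=\MM\mathcal Vg+(\mathcal Hg)\vp'-g$$
is continuous, and
$$|\mathcal Vg|\ls r^{-p+1/4}\|g\|,\qquad|Eg|\ls r^{-p-\delta}\|g\|.$$
\end{lem}

\begin{proof}
Let $\|g\|\le1$. All blocks of $F'$ below are evaluated at $\vp$.

\emph{Gain of regularity.} In the variables $(t,x)$, let $v^0$ be the bounded periodic solution of the triangular system
$$-\partial_tv^0_J+F'_{JJ}v^0_J=g_J,\qquad(D\Delta-\partial_t-1)v^0_I=g_I-F'_{IJ}v^0_J,\qquad\partial_\nu v^0_I=0.$$
The first equation is solved at each $x$ by (\ref{ode}). The second consists of scalar heat equations, for which a multiple of $(R+n)^{-p}$ is a barrier. Hence $|v^0|\ls r^{-p}$. By local $W^{2,1}_q$ estimates, $\nabla v_I^0$ and the local $C^{1/2}$ norm of $v_I^0$ in $(t,x)$ are also $O(r^{-p})$. The remaining source
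$$g^1:=g-\MM v^0=-\big((F'_{II}+1)v^0_I,\ F'_{JI}v_I^0\big)$$
involves only $v_I^0$. It is therefore $O(r^{-p})$ in the local $C^{1/2}$ norm, also in the variables $(x,\xi)$.

\emph{Localisation.} Cover $\overline\Omega$, with bounded overlap, by patches with centres $x_j$ and radii comparable with $r_j^{1/4}$, where $r_j=|x_j|$. A patch is of one of two kinds:
\begin{itemize}
\item a disc contained in $\Omega$, with Cartesian coordinates $y$ whose first axis is directed by $P(x_j)$;
\item a half-disc in the coordinates $y=(\sigma-\sigma(x_j),n)$, with $x_j\in\partial\Omega$.
\end{itemize}
By normalising bump functions that are radial in $y$, we get a partition of unity $(\omega_j)$ with $\partial_\nu\omega_j=0$. Let $\tilde\omega_j$ be a cut-off function supported in the patch and equal to $1$ on the support of $\omega_j$. The derivatives of order $i$ of $\omega_j$ and $\tilde\omega_j$ are $O(r_j^{-i/4})$. These functions do not depend on $(\beta,\rho)$. Let
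$$\MM_0=\ML+D(\Delta_y+2\partial_{y_1}\partial_\xi).$$
Its symbol in $y$ is $\ML(k)$. By (\ref{flat}) and (\ref{M}), the operator
\begin{equation}\label{freeze}
v\mapsto\MM(\omega_jv)-\omega_j\MM_0v
\end{equation}
acts only on $v_I$, has order at most $2$ in $(y,\xi)$, and has coefficients $O(r_j^{-1/4})$.

\emph{Solution on a patch.} Extend $g_j=\tilde\omega_jg^1$ to $y\in\R^2$ by zero, after even reflection in the case of a half-disc. Let $\Pi_\ell$ be the Fourier multiplier in $y$ with symbol $\vartheta(\ell|k|)$, and let $\mathcal T_\ell$ be the multiplier with symbol
$$\big(\vartheta(\ell^{-2}|k|)-\vartheta(\ell|k|)\big)\ML(k)^{-1}.$$
This symbol is supported in $\ell^{-1}\le|k|\le2\ell^2$. By Lemma \ref{resolvent}, its derivatives of order $i$ are $O(\ell^{4+6i})$ as operators from $\X_L$ to $\MD_L$. Three integrations by parts show that the kernel of $\mathcal T_\ell$ and its first two derivatives in $y$ are $O(\ell^{30}(1+|y|)^{-3})$. With $\ell=r_j^\delta$, set
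$$v_j=G\,\Pi_\ell g_j+\mathcal T_\ell g_j,\qquad h_j=\Pi_\ell\langle\psi,g_j\rangle.$$
These functions are real, and they are even in $y_2$ in the case of a half-disc. The function $v_j$ and its first two derivatives in $y$ are $O(r_j^{-p+30\delta})$ in $\MD_L$. Each derivative of $\Pi_\ell g_j$ in $y$ gains a factor $\ell^{-1}$, so
$$\MM_0v_j=\Pi_\ell g_j-h_j\vp'+(\Pi_{\ell^{-2}}-\Pi_\ell)g_j+O(\ell^{-1}r_j^{-p})=g_j-h_j\vp'+O(r_j^{-p-\delta}).$$
The last equality uses the $C^{1/2}$ bound on $g_j$.

Finally, define
$$\mathcal Vg=v^0+\sum_j\omega_jv_j,\qquad\mathcal Hg=\sum_j\omega_jh_j.$$
Then $\mathcal Vg$ is admissible. The errors (\ref{freeze}) are $O(r^{-p+30\delta-1/4})$, and $31\delta<1/4$. This proves both estimates.
\end{proof}

\subsection{Equation on $\mathcal N(\ML)$}
The coefficient of $\vp'$ is a local average of $\langle\psi,g\rangle$, up to a smaller error.

\begin{lem}\label{kernel}
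If $\|g\|\ls1$ and $|\langle\psi,g\rangle|\ls r^{-1-\delta/3}$, then $|\nabla^i\mathcal Hg|\ls r^{-1-\delta/3-i\delta}$ for $0\le i\le3$.
\end{lem}

\begin{proof}
Let $\Phi=\langle D\psi,\nabla v^0\rangle-\langle D\psi',v^0\rangle P$, where the gradient is taken at fixed $t$. This vector field is $O(r^{-p})$ and is tangent to $\partial\Omega$. An integration by parts in time and the equation $\ML^*\psi=0$ give
$$\langle\psi,\MM v^0\rangle=\operatorname{div}\Phi+\langle D(\gamma\psi''+\Delta\chi\,\psi'),v^0\rangle.$$
Hence $\langle\psi,g^1\rangle=-\operatorname{div}\Phi+O(r^{-1-\delta/3})$. Now
$$h_j(y)=\int_\Omega k_j(y,x')\,\langle\psi,g^1\rangle(x')\,dx'.$$
Here $k_j$ is the kernel of $\Pi_\ell$, plus its reflection in the case of a half-disc, multiplied by $\tilde\omega_j(x')$ and by a Jacobian. It satisfies
$$\|\nabla_y^ik_j(y,\cdot)\|_{L^1}\ls r_j^{-i\delta},\qquad\|\nabla_{x'}\nabla_y^ik_j(y,\cdot)\|_{L^1}\ls r_j^{-(i+1)\delta}.$$
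We integrate the divergence by parts, which produces no boundary term. Its contribution to $\nabla^ih_j$ is $O(r_j^{-p-\delta-i\delta})$. Since $p+\delta=1+\delta/2$, the lemma follows.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{reduction}}
We take $v=\mathcal Vg$ in (\ref{split}). Then (\ref{reduced}) holds with $h=\mathcal Hg$, provided that
\begin{equation}\label{fixed}
g=-g_0-Eg-N(\mathcal Vg).
\end{equation}
By Lemma \ref{rest}, $\|g_0\|\le C_0$ for some constant $C_0$. On the ball $\|g\|\le2C_0$, Lemma \ref{range} gives $|\gt Y+\mathcal Vg|\ls r^{-3/5}$. Therefore
$$|N(\mathcal Vg)|\ls r^{-6/5},\qquad|N(\mathcal Vg)-N(\mathcal Vg')|\ls r^{-3/5-p+1/4}\|g-g'\|.$$
For large $R$, the right-hand side of (\ref{fixed}) is a contraction of this ball, with ratio $O(R^{-\delta})$. Its fixed point yields an admissible $u$ that satisfies (\ref{profile}). By (\ref{fixed}), $|g+g_0|\ls r^{-1-\delta/2}$. Lemmas \ref{rest} and \ref{kernel} then give the bounds on $h$.

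To prove continuity, rescale the period in $\xi$ to $1$, and let $(\beta,\rho)$ converge in $\MK$. By Theorem \ref{phase}, $L$ converges, and $\gt$ and $g_0$ converge locally uniformly. Suppose that $g$ stays bounded in $\X^p$ and converges locally uniformly. Then so does $v^0$: for $v_J^0$ this follows from (\ref{ode}), and for $v_I^0$ from local estimates and the uniqueness of bounded solutions. On each patch, $v_j$ and $h_j$ are given by operators that are continuous in $L$ and $P(x_j)$. Hence $\mathcal Vg$, $\mathcal Hg$ and $Eg$ converge locally uniformly. Each Picard iterate of (\ref{fixed}) is thus continuous in $(\beta,\rho)$. The iterates converge uniformly on $\MK$, so $g$ and $h$ are continuous too.

For the disc and a radial $\rho$, the function $g_0$ is radial in $x$, and $\MM$ commutes with rotations of $x$ at fixed $\xi$. For radial $g$ we replace $\mathcal Vg$ and $\mathcal Hg$ by their angular averages. Lemmas \ref{range} and \ref{kernel} remain true, and we solve (\ref{fixed}) among radial functions. \qed

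\section{The FitzHugh--Nagumo system: proof of Theorem \ref{thmFHN}}\label{s4}
Here $D=\operatorname{diag}(1,0)$, and $\ML$ is again the linearisation at the pulse. Constants do not depend on $\e$, and $o(\cdot)$ refers to $\e\to0$. We use two known facts about the fast pulse $\vp=(U,W)$.
\begin{itemize}
\item[(F1)] Its speed tends to $c_0=\sqrt2(\frac12-\theta)$, and its orbit tends to a singular orbit made of a front, a back, and two arcs on which $f'<0$ \cite{JKL,CdRS}. Thus there are points $\xi_1,\xi_2$ with $|\xi_1-\xi_2|\to\infty$ such that $U(\xi_j+\cdot)\to U_j$ locally uniformly. Each $U_j$ is a monotone solution of $U_j''+c_0U_j'+f(U_j)=\text{const}$ whose limits satisfy $f'<0$. Outside a fixed distance from $\{\xi_1,\xi_2\}$ we have $f'(U)\le0$.
\item[(F2)] For some $b_0>0$, the spectrum of $\ML$ lies in $\{0\}\cup\{\re\la\le-b_0\e\}$, and $0$ is algebraically simple. Stability is due to Jones \cite{Jones} and Yanagida \cite{Yanagida}. For this quantitative form see \cite{CdRS}.
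\end{itemize}
Hypothesis (H1) is immediate, and (F2) gives the first part of (H2).

\subsection{Symmetrisation of the problem}
Consider $(\ML-k^2D)w=\la w$ with $\re\la>-\e b$. The limit equation at infinity has a solution proportional to $e^{\nu\xi}$ only if $\la$ is an eigenvalue of
$$\begin{pmatrix}\nu^2+c\nu-\theta-k^2&-\sqrt\e\\ \sqrt\e&c\nu-\e b\end{pmatrix}.$$
If $-c/2\le\re\nu\le0$, the Hermitian part of this matrix is at most $-\e b$, so this does not happen. By exponential dichotomy, eigenfunctions and Jordan chains are therefore bounded if and only if their products with $e^{c\xi/2}$ belong to $L^2$. As in \cite{Pauthier}, we use this weight to symmetrise. Eliminating $w_2$, we find that $v=e^{c\xi/2}w_1$ solves
\begin{equation}\label{scalar}
Av-\e K_\la v=\mu v,\qquad\mu=\la+k^2,
\end{equation}
where
$$A=\partial_\xi^2+f'(U)-\frac{c^2}4,\qquad K_\la=\Big(\la+\e b+\frac{c^2}2-c\partial_\xi\Big)^{-1}.$$
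For $\re\la\ge-c^2/4$, the operator $K_\la$ is a convolution with an exponentially decaying kernel. It is analytic in $\la$, and $\|K_\la\|+\|\partial_\la K_\la\|\ls1$ on $L^2$.

The operator $\partial_\xi^2+f'(U_j)-c_0^2/4$ has the null vector $e^{c_0\xi/2}U_j'$, which does not change sign. So $0$ is its largest eigenvalue, and it is simple and isolated. By (F1) and the IMS localisation formula \cite{CFKS}, there is a small $\mu_0>0$ such that the spectrum of $A$ in $(-2\mu_0,\infty)$ consists of two eigenvalues, both $o(1)$. Their spectral subspace has a real orthonormal basis that is $o(1)$-close to the two normalised null vectors, translated to $\xi_1$ and $\xi_2$.

For $|\la|,|\mu|\le\mu_0$ we solve (\ref{scalar}) on the orthogonal complement of this subspace. The problem reduces to $\det(\mu-M(\la,\mu))=0$, where $M$ is an analytic $2\times2$ matrix, equal to the compression of $A-\e K_\la$ up to $O(\e^2)$. With $M_0=M(0,0)$, which is real, we have
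\begin{equation}\label{matrix}
M(\la,\mu)=M_0+O(\e|\la|+\e|\mu|),\qquad M_0=o(1),\qquad M_0-M_0^{\mathsf T}=o(\e).
\end{equation}
The last estimate holds because $A$ is symmetric and $|\xi_1-\xi_2|\to\infty$. Both eliminations use invertible analytic families, so they preserve algebraic multiplicities.

\subsection{Conclusion of the proof}
Since $\ML\vp'=0$, the matrix $M_0$ is singular. Let $m_0$ be its trace. By (\ref{matrix}), $\|M_0\|\ls|m_0|+o(\e)$, and
$$\det(\la-M(\la,\la))=\la\big(\la-m_0+O(\e|\la|+\e|m_0|+\e^2)\big).$$
Let $b_1=\min(b,b_0)/4$. If $m_0>-b_1\e$, the second factor changes sign between $-2b_1\e$ and $\mu_0$. Then $\ML$ has two eigenvalues in this interval, counted with multiplicity, which contradicts (F2). So $m_0\le-b_1\e$ and $\|M_0\|\ls|m_0|$. For $\mu\ne0$ with $\re\mu\ge m_0/2$, it follows that
$$\|(\mu-M_0)^{-1}\|=\Big\|\frac{\mu-m_0+M_0}{\mu(\mu-m_0)}\Big\|\ls\frac1{|\mu|}.$$
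By (\ref{matrix}), if (\ref{scalar}) has a nonzero solution with $|\la|,|\mu|\le\mu_0$ and $\re\mu\ge m_0/2$, then
\begin{equation}\label{final}
|\la+k^2|\ls\e|\la|.
\end{equation}

Now let (\ref{scalar}) have a nonzero solution with $\re\la\ge0$. Then $\re\mu\ge0$ and $|\la|\le|\mu|$. Taking the scalar product of (\ref{scalar}) with $v$ gives $\mu=o(1)$. So (\ref{final}) applies, and it forces $\la=k=0$. This proves (H2).

Finally, for small $k$ the simple eigenvalue $0$ of $\ML$ continues to an eigenvalue $-dk^2+O(k^4)$ of $\ML-k^2D$. We insert it in (\ref{final}) and let $k\to0$ with $\e$ fixed. We get $|1-d|\ls\e|d|$, hence $d=1+O(\e)$, which proves (H3). \qed

\section*{Remarks and questions}
\begin{itemize}
\item If $D$ is the identity, then $d=1$, and (H2) follows from spectral stability on the line with a simple zero eigenvalue. Theorem \ref{main} thus also covers the doubly diffusive FitzHugh--Nagumo pulses of \cite{CJ}.
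\item We prove neither uniqueness nor stability of the spiral. Hypothesis (H2) only concerns the imaginary axis, so stability would require further assumptions.
\item The size of the obstacle is used throughout the proof, and for (\ref{FHN}) the threshold $R_0$ depends on $\e$. Finding the smallest obstacle that sustains a spiral is a separate problem.
\item The positivity of $\kappa$ is used to construct $\chi_0$ and to confine the diffusion to the boundary layer. We do not know the corrections to (\ref{period}) caused by flat pieces or corners of the boundary.
\end{itemize}

\end{document}
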